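\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\mathrm{SL}}
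\newcommand{\Heeg}{\textup{(\textbf{Heeg})}}
\newcommand{\Irr}{\textup{(\textbf{Irr})}}
\newcommand{\Tam}{\textup{(\textbf{Tam})}}

\begin{document}

\title{Non-vanishing of $p$-adic heights in anticyclotomic towers via Tamagawa numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cyclotomic $p$-adic height pairing on a $p$-ordinary elliptic curve is non-degenerate at all but finitely many ring class characters of $p$-power conductor, when the root number is $-1$ and a local hypothesis holds. Its main requirement is that $p$ divide the Tamagawa number at an inert prime. The curves in question have no complex multiplication and their ranks are unrestricted. For every $p\geq 5$ and every imaginary quadratic field, they make up a positive proportion of all elliptic curves over $\QQ$. The proof identifies the leading $p$-adic digit of the $\Lambda$-adic height of Heegner points with a product of two theta elements on a definite quaternion algebra.
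\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $E_{/\QQ}$ be an elliptic curve with conductor $N$ and minimal discriminant $\Delta_E$, and let $p\geq 5$ be a prime of good ordinary reduction. Let $K$ be an imaginary quadratic field whose discriminant $D$ is coprime to $N$. The prime $p$ may be split, inert or ramified in $K$. We write $N=N^+N^-$, where the prime factors of $N^+$ (resp.\ of $N^-$) are split (resp.\ inert) in $K$. Let $H_n$ be the ring class field of $K$ of conductor $p^n$, and put $H_\infty=\bigcup_n H_n$ and $G=\Gal(H_\infty/K)$. For a character $\chi\colon G\to\overline{\QQ}_p^{\times}$ of finite order, we let $E(\chi)$ denote the $\chi$-eigenspace of $E(H_\infty)\otimes\overline{\QQ}_p$.

Schneider \cite{Sch82,Sch85} conjectured that the cyclotomic $p$-adic height pairing is non-degenerate. In particular, the pairings
\begin{equation}\label{eq_pairing}
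E(\chi)\times E(\chi^{-1})\longrightarrow\overline{\QQ}_p
\end{equation}
should be perfect. When the root number is $-1$, these spaces contain non-zero Heegner points for almost all $\chi$. For curves without complex multiplication, it is an open problem to show that \eqref{eq_pairing} is then non-zero for almost all characters of the anticyclotomic $\ZZ_p$-extension. This is the problem of the non-vanishing of the $\Lambda$-adic regulator of Perrin-Riou and Mazur--Rubin; cf.\ \cite{PR87,MR02,How05}.

We solve this problem under the hypotheses below. For a prime $\ell\mid N^-$, let us put
$$c_\ell:=\ord_\ell(\Delta_E)\,,\qquad t_\ell:=\ord_p(c_\ell)-\ord_p(\ell^{p-1}-1)\,.$$
\begin{itemize}
\item[\textbf{Heeg})] $N^-$ is the square-free product of an even number of primes.
\item[\textbf{Irr})] The $G_\QQ$-module $E[p]$ is irreducible.
\item[\textbf{Tam})] There is a prime $\ell_0\mid N^-$ with both of the following properties:
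\begin{itemize}
\item[\textbf{Tam1})] $t_{\ell_0}\geq 0$, and $t_{\ell_0}>t_\ell$ for all other primes $\ell\mid N^-$.
\item[\textbf{Tam2})] $G_{\QQ_{\ell_0}}$ does not act on $E[p]$ by scalars.
\end{itemize}
\end{itemize}
Under \Heeg, the integer $c_\ell$ is the Tamagawa number of $E_{/K}$ at $\ell$. The hypothesis \Tam\ holds, for instance, if $p\mid c_\ell$ for exactly one prime $\ell\mid N^-$, and this prime satisfies $\ell\not\equiv 1 \pmod p$ and $\ell^{p-1}\not\equiv 1\pmod{p^2}$.

\begin{lthm}\label{thm_main}
Suppose that \Heeg, \Irr\ and \Tam\ hold.
\begin{itemize}
\item[i)] For all but finitely many characters $\chi$ of $G$ of finite order, the space $E(\chi)$ is one-dimensional and the pairing \eqref{eq_pairing} is perfect.
\item[ii)] Let $K_n$ be the $n$-th layer of the anticyclotomic $\ZZ_p$-extension of $K$. For all sufficiently large $n$, the kernel of $\Tr\colon E(K_n)\to E(K_{n-1})$ has rank $(p-1)p^{n-1}$, and the cyclotomic $p$-adic height pairing is non-degenerate on it.
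\item[iii)] If $p$ splits in $K$, then the cyclotomic $p$-adic $L$-function $L_p(E_{/K},\chi,s)$ has a simple zero at $s=1$ for all but finitely many $\chi$.
\end{itemize}
\end{lthm}

\begin{remark}
For each $p\geq5$ and each $K$, our hypotheses hold for a positive proportion of elliptic curves over $\QQ$; cf.\ \S\ref{subsec_examples}. They involve neither the rank of $E(K)$, nor its Selmer group, nor the class number of $K$, and they allow $p$ to be anomalous. On the other hand, the divisibility of some $c_\ell$ by $p$ is essential to our method. We do not solve the problem when \Tam\ fails (apart from the case in Remark~\ref{rem_tie}). In particular, we prove nothing when $N^-=1$. \hfill$\triangle$
\end{remark}

Theorem~\ref{thm_main} follows from a congruence for the $\Lambda$-adic height $\sH\in\ZZ_p[[G]][1/p]$ of Heegner points (Theorem~\ref{thm_congruence}). It implies that the $\mu$-invariant of \emph{every} branch of $\sH$ equals $-t_{\ell_0}$, and it gives a formula for the valuations of the heights (Corollary~\ref{cor_mu}).

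\subsection{An overview}

\subsubsection{A review of earlier work}
The non-triviality of Heegner points along $H_\infty/K$ was conjectured by Mazur and proved by Cornut and Vatsal \cite{Cor02,Vat03,CV07}. Since $p$-adic heights have no positivity, this does not show that their heights are non-zero.

For CM elliptic curves, Bertrand \cite{Ber82} proved a non-vanishing theorem for $p$-adic heights by transcendence methods. Rubin used it, in the appendix to \cite{AH06}, to show that the $\Lambda$-adic regulator over the field of complex multiplication is non-zero. Burungale \cite{Bur15} determined the $\mu$-invariant of the cyclotomic derivative of a Katz $p$-adic $L$-function, and Burungale--Disegni \cite{BuD20} deduced the generic non-vanishing of $p$-adic heights on a class of CM abelian varieties. These are the closest precedents for Theorem~\ref{thm_main} and Corollary~\ref{cor_mu}. All of them depend on complex multiplication.

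At supersingular primes, one obtains non-vanishing results by comparing the heights attached to the two Frobenius eigenvalues; see \cite{Kob13} and the recent work \cite{AKS26}. This does not reach the canonical height at an ordinary prime. For ordinary curves without complex multiplication, the results on the $\Lambda$-adic regulator that we know of are numerical verifications for individual triples $(E,K,p)$, as in the work of Balakrishnan--\c{C}iperiani--Stein \cite{BCS15}. The relation between $\sH$ and the derivative of the two-variable $p$-adic $L$-function is due to Howard \cite{How05} for modular curves, and to Disegni \cite{Dis17} for Shimura curves.

\subsubsection{A sketch of the proof of Theorem~\ref{thm_main}}
The argument passes from the indefinite quaternion algebra that carries the Heegner points to a definite one. It has three steps.
\begin{itemize}
\item Component groups contribute denominators to $p$-adic heights. On norm-compatible points, only the primes dividing $N^-$ contribute modulo $p\ZZ_p$, because they split completely in $H_\infty/K$; cf.\ Proposition~\ref{prop_polar} and Lemma~\ref{lemma_norms}. That component groups govern these denominators goes back to Mazur and Tate \cite{MT83}. See also Wuthrich's study \cite{Wut04} of $p$-adic heights in families.
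\item The images of Heegner points in the component groups above $\ell\mid N^-$ form a theta element $\theta_\ell\in\FF_p[[G]]$ on the definite quaternion algebra of discriminant $N^-/\ell$. This is the mechanism behind the first reciprocity law of Bertolini--Darmon \cite{BD05}. Together with the first step, it gives
$$p^{t_{\ell_0}}\sH\equiv(\text{unit})\cdot\theta_{\ell_0}\,\theta_{\ell_0}^{\iota}\pmod p\,.$$
\item Every branch of $\theta_{\ell_0}$ is non-zero (Proposition~\ref{prop_theta}). Here we follow Vatsal's proof \cite{Vat03} of the vanishing of anticyclotomic $\mu$-invariants, in the adelic form of \cite{CV07,CH18}. We give the argument in full, since our automorphic form is only defined modulo $p$.
\end{itemize}

\section{Preliminaries}

\subsection{Basic set-up}\label{subsec_setup}
We assume throughout that \Heeg\ and \Irr\ hold and that $N^->1$. We let $a_r$ denote the trace of Frobenius of $E$ at a prime $r\nmid N$, and $\alpha\in\ZZ_p^\times$ the unit root of $X^2-a_pX+p$. We use the branch of the logarithm with $\log_p(p)=0$. Thus $\log_p(\QQ_p^\times)=p\ZZ_p$, and $t_\ell=\ord_p(c_\ell/\log_p\ell)$. For a ring $A$ we put $\widehat A=A\otimes\widehat\ZZ$, and $\widehat A^{(r)}$ denotes its part away from $r$.

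For each $\ell\mid N^-$ we fix an embedding $\overline\QQ\hookrightarrow\overline\QQ_\ell$. The curve $E$ has split multiplicative reduction over the unramified quadratic extension $K_\ell$ of $\QQ_\ell$. We fix a Tate uniformisation over $K_\ell$. The valuation then induces the map
$$\kappa_\ell\colon E(\QQ_\ell^{\rm ur})\longrightarrow\ZZ/c_\ell\ZZ$$
onto the component group. When $p\mid c_\ell$, we write $\overline\kappa_\ell$ for its reduction modulo $p$.

\subsection{The ring class tower}\label{subsec_tower}
Let us put $G_n=\Gal(H_n/K)$. Class field theory gives an isomorphism
$$\widehat K^\times\big/K^\times\widehat\QQ^\times\widehat\cO_K^{(p)\times}\xrightarrow{\ \sim\ }G\,,\qquad a\longmapsto\sigma_a\,.$$
We have $\Gal(H_\infty/H_1)\simeq\ZZ_p$. For $n\geq1$, the extension $H_{n+1}/H_n$ has degree $p$ and is totally ramified at the primes above $p$. The primes dividing $N$ are unramified in $H_\infty/\QQ$, and $\ell\cO_K$ splits completely in $H_\infty/K$ for every $\ell\mid N^-$. In particular, $\kappa_\ell$ is defined on $E(H_\infty)$.

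Let $\Delta$ be the torsion subgroup of $G$, which is finite. Let $D'$ be the product of the primes $s\neq p$ dividing $D$. For each of them we choose a uniformiser $\varpi_s\in K_s$, and we put $\varpi_d=\prod_{s\mid d}\varpi_s\in\widehat K^\times$ for $d\mid D'$. Finally, we set
$$\Delta_0:=\{\delta\in\Delta:\ \delta=\sigma_a\text{ for some }a\in\widehat K^\times\text{ with }a_p\in K^\times\QQ_p^\times\}\,.$$

\begin{lemma}\label{lemma_tower}
\
\begin{itemize}
\item[i)] The decomposition group in $G$ of a prime dividing $N^+$ is open.
\item[ii)] The map $d\mapsto\sigma_{\varpi_d}$ is a bijection from the set of positive divisors of $D'$ onto $\Delta_0$.
\item[iii)] $E(H_\infty)[p]=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $a\in\widehat K^\times$ has $a_p=1$ and $\sigma_a=1$. Write $a=bqu$ with $b\in K^\times$, $q\in\widehat\QQ^\times$ and $u\in\widehat\cO_K^{(p)\times}$. The component at $p$ shows that $b\in K^\times\cap\QQ_p^\times=\QQ^\times$. Hence the group
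$$\widehat K^{(p)\times}\big/\widehat\QQ^{(p)\times}\widehat\cO_K^{(p)\times}\ \simeq\bigoplus_{r\neq p\ \text{split}}\ZZ\ \oplus\ \bigoplus_{s\mid D'}\ZZ/2\ZZ$$
injects into $G$. The Frobenius of a split prime $r\ne p$ therefore has infinite order, which proves (i). An id\`ele with $a_p\in K^\times\QQ_p^\times$ can be modified by an element of $K^\times\widehat\QQ^\times$ so that $a_p=1$. Thus $\Delta_0$ is the torsion subgroup of the displayed group, which proves (ii).

The subgroup $E(H_\infty)[p]$ is $G_\QQ$-stable. If it were non-zero, then \Irr\ and the Weil pairing would give $\mu_p\subset H_\infty$. This is impossible for $p\geq 5$, as the abelianisation of the generalised dihedral group $\Gal(H_\infty/\QQ)$ has exponent $2$.
\end{proof}

\subsection{Iwasawa algebras}\label{subsec_iwasawa}
We fix a decomposition $G=\Delta\times\Gamma$ with $\Gamma\simeq\ZZ_p$. The fixed field of $\Delta$ is the anticyclotomic $\ZZ_p$-extension. Let $\cO$ be the extension of $\ZZ_p$ generated by the values of the characters of $\Delta$, and let $\FF$ be its residue field. We denote by $\iota$ the involution of a group algebra induced by inversion.

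A character $\psi$ of $\Delta$ defines compatible ring homomorphisms $\ZZ_p[[G]]\to\cO[[\Gamma]]$ and $\FF_p[[G]]\to\FF[[\Gamma]]$. We denote both by $\xi\mapsto\xi_\psi$, and call $\xi_\psi$ the $\psi$-\emph{branch} of $\xi$. We do not require $|\Delta|$ to be prime to $p$. Note that $(\xi^\iota)_\psi=(\xi_{\psi^{-1}})^\iota$.

Suppose that $\xi\in\cO[[\Gamma]]$ has non-zero image in $\FF[[\Gamma]]\simeq\FF[[T]]$, and let $\lambda$ be the order of this image at $T=0$. By the Weierstrass preparation theorem,
\begin{equation}\label{eq_weierstrass}
\ord_p\nu(\xi)=\frac{\lambda}{(p-1)p^{k-1}}
\end{equation}
for every character $\nu$ of $\Gamma$ of sufficiently large order $p^k$.

\section{Height pairings and component groups}

\subsection{The canonical height}
We denote by $\langle\,,\,\rangle_n$ the canonical cyclotomic $p$-adic height pairing on $E(H_n)$; cf.\ \cite{Sch82,MT83}. We do not divide by the degree of $H_n$. The pairing is symmetric and $G_n$-invariant, and it satisfies
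\begin{equation}\label{eq_projection}
\langle P,Q\rangle_{n+1}=\langle\Tr_{H_{n+1}/H_n}P,Q\rangle_n\,,\qquad P\in E(H_{n+1}),\ Q\in E(H_n)\,.
\end{equation}

\subsubsection{}
We fix a minimal Weierstrass equation for $E$ over $\ZZ$. It remains minimal at every prime of $H_n$. Let $M_n\subset E(H_n)$ be the subgroup of points that lie in the formal group at every $v\mid p$, and have non-singular reduction at every $v\mid N^+$. We impose \emph{no} condition at the primes dividing $N^-$. The group $M_n$ has finite index, and it is torsion-free by Lemma~\ref{lemma_tower}(iii).

For a prime $v\nmid p$ of $H_n$, let $\lambda_v$ be the N\'eron local height for the normalised valuation $\ord_v$, as in \cite[Chapter VI]{Sil94}. We put $i_v=2\lambda_v-\frac16\ord_v(\Delta_E)$. By \cite[Theorems VI.4.1 and VI.4.2]{Sil94}, we have
\begin{equation}\label{eq_local}
i_v(P)=\begin{cases}\max\{0,-\ord_v x(P)\}&\text{if $P\neq0$ has non-singular reduction at $v$},\\[2pt]
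j^2/c_\ell-j&\text{if $v\mid\ell\mid N^-$ and $P$ lies on the component $j$, with $0<j<c_\ell$}.\end{cases}
\end{equation}
Let $\boldsymbol\sigma$ be the $p$-adic sigma function of Mazur and Tate \cite{MT91}. Its coefficients lie in $\ZZ_p$.

\begin{lemma}\label{lemma_height}
Up to a non-zero normalising constant, which we fix by this formula, every non-zero $P\in M_n$ satisfies
\begin{equation}\label{eq_height}
\langle P,P\rangle_n=\sum_{v\nmid p}i_v(P)\log_p(\mathbf Nv)-2\sum_{v\mid p}\log_p N_{H_{n,v}/\QQ_p}\,\boldsymbol\sigma(P)\,.
\end{equation}
\end{lemma}

\begin{proof}
When $P$ has non-singular reduction everywhere, this is the usual formula for the canonical height; cf.\ \cite[\S2]{MST06}. Every $P\in M_n$ has a non-zero multiple of this kind. It therefore suffices to check that the right-hand side is multiplied by $m^2$ when $P$ is replaced by $mP$. Let $f_m$ be the $m$-th division polynomial. By \cite[Exercise 6.4]{Sil94} and \cite[Theorem 3.1]{MT91},
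$$i_v(mP)=m^2i_v(P)+2\ord_vf_m(P)\,,\qquad\boldsymbol\sigma(mP)=\pm\boldsymbol\sigma(P)^{m^2}f_m(P)\,.$$
The terms involving $b=f_m(P)\in H_n^\times$ cancel, since $\sum_{v\nmid p}\ord_v(b)\log_p(\mathbf Nv)=\log_pN_{H_n/\QQ}(b)$.
\end{proof}

\subsection{The height modulo $p\ZZ_p$}
We extend $\langle\,,\,\rangle_n$ and $\kappa_\ell$ to $E(H_n)\otimes\ZZ_p$ by linearity, so that $\kappa_\ell$ takes values in $\ZZ_p/c_\ell\ZZ_p$.

\begin{proposition}\label{prop_polar}
For all $P,Q\in M_n\otimes\ZZ_p$, we have
$$\langle P,Q\rangle_n\equiv\sum_{\ell\mid N^-}\frac{2\log_p\ell}{c_\ell}\sum_{\tau\in G_n}\kappa_\ell(\tau P)\,\kappa_\ell(\tau Q)\pmod{p\ZZ_p}\,.$$
\end{proposition}

\begin{proof}
Since $\log_p\ell\in p\ZZ_p$, the right-hand side is a well-defined symmetric $\ZZ_p$-bilinear form with values in $\QQ_p/p\ZZ_p$. As $p$ is odd, it suffices to treat the case where $P=Q$ is a non-zero element of $M_n$.

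In \eqref{eq_height}, the terms with $v\mid p$ belong to $\log_p(\QQ_p^\times)=p\ZZ_p$. So do the terms with $v\nmid pN^-$, for which $i_v(P)$ is an integer. The primes above $\ell\mid N^-$ correspond to the embeddings $H_n\xrightarrow{\tau}H_n\subset K_\ell$ with $\tau\in G_n$. For the prime $v$ attached to $\tau$, we have $\mathbf Nv=\ell^2$, and $i_v(P)\equiv\kappa_\ell(\tau P)^2/c_\ell\pmod\ZZ$ by \eqref{eq_local}. The proposition follows.
\end{proof}

\begin{lemma}\label{lemma_norms}
Let $P_n\in E(H_n)\otimes\ZZ_p$ satisfy $\Tr_{H_{n+1}/H_n}P_{n+1}=P_n$ for all $n\geq1$. Then $P_n\in M_n\otimes\ZZ_p$.
\end{lemma}

\begin{proof}
Let $w$ be a prime of $H_\infty$ dividing $pN^+$. Let $\rho_w$ be the map from $E(H_\infty)$ to the reduction of $E$ at $w$ if $w\mid p$, and to the component group at $w$ if $w\mid N^+$. Since $\ZZ_p$ is flat over $\ZZ$, it suffices to prove that $\rho_w\otimes\ZZ_p$ kills $P_n$ for each such $w$.

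In both cases the image of $\rho_w$ is finite, and the decomposition group of $w$ is open. For $w\mid p$ this holds because $H_\infty/H_1$ is totally ramified at $w$, and for $w\mid N^+$ we use Lemma~\ref{lemma_tower}(i). We choose $k\geq n$ such that $\Gal(H_\infty/H_k)$ fixes $w$ and $\rho_w(E(H_k))=\rho_w(E(H_\infty))$. Then $\Gal(H_\infty/H_k)$ acts trivially on the image of $\rho_w$, so that
$$\rho_w(\tau P_k)=p^{m-k}\rho_w(\tau P_m)\qquad\text{for all }\tau\in G,\ m\geq k\,.$$
The right-hand side vanishes for large $m$. As $P_n$ is a sum of conjugates of $P_k$, we conclude that $\rho_w(P_n)=0$.
\end{proof}

\section{A review of Heegner points}

\subsection{The Shimura curve parametrisation}\label{subsec_param}
Let $B$ be the indefinite quaternion algebra over $\QQ$ of discriminant $N^-$, and let $R\subset B$ be an Eichler order of level $N^+$. We fix an embedding $K\hookrightarrow B$ with $K\cap R=\cO_K$. Let $X_{/\QQ}$ be the Shimura curve with complex points
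$$X(\mathbb C)=B^\times\backslash(\mathbb C-\mathbb R)\times\widehat B^\times/\widehat R^\times\,,$$
and let $J$ be its Jacobian.

By modularity, the Jacquet--Langlands correspondence and Faltings' isogeny theorem, $\Hom_\QQ(J,E)$ has rank one. By \Irr, the optimal quotient of $J$ in the isogeny class of $E$ admits an isogeny to $E$ of degree prime to $p$. We may therefore fix $\pi\colon J\to E$ such that
\begin{equation}\label{eq_surjective}
\pi(J[p])=E[p]\,.
\end{equation}
We have $\pi\circ T_r=a_r\pi$ for $r\nmid N$, and $\pi\circ w_\ell=\pm\pi$ for the Atkin--Lehner involution $w_\ell$ at $\ell\mid N^-$.

By \Irr\ and the Chebotarev density theorem, there is a prime $r_0\nmid NDp$ with $a_{r_0}\not\equiv r_0+1\pmod p$. We define a morphism over $\QQ$ by
$$\varphi\colon X\longrightarrow E\,,\qquad x\longmapsto\pi\big((T_{r_0}-r_0-1)\,x\big)\,,$$
and we extend it additively to divisors. It satisfies $\varphi(T_rx)=a_r\varphi(x)$ and $\varphi\circ w_\ell=\pm\varphi$.

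\subsection{Heegner points of $p$-power conductor}
Let $z\in\mathbb C-\mathbb R$ be a fixed point of $K^\times$. For $g\in\widehat B^\times$, we put $x(g)=[z,g]\in X(\mathbb C)$. This point is defined over the ring class field of the order $K\cap g\widehat Rg^{-1}$. We normalise the map $a\mapsto\sigma_a$ so that Shimura's reciprocity law reads $\sigma_a\,x(g)=x(ag)$.

\subsubsection{}\label{subsubsec_tree}
Consider the Bruhat--Tits tree, whose set of vertices is $B_p^\times/\QQ_p^\times R_p^\times$, and let $v_0$ be its base vertex. We say that $gv_0$ has conductor $p^n$ if $K_p\cap gR_pg^{-1}=\ZZ_p+p^n\cO_{K,p}$. We choose a path $v_0,v_1,v_2,\dots$ in which $v_n$ has conductor $p^n$. We fix $\eta\in B_p^\times$ with $\eta v_0$ adjacent to $v_0$. For $n\geq1$, we choose $g_n\in B_p^\times$ with
$$g_nv_0=v_n\,,\qquad g_n\eta v_0=v_{n-1}\,,$$
and we put $g_0=1$. We set $y_n=\varphi(x(g_n))\in E(H_n)$. Note that $y_{n-1}=\varphi(x(g_n\eta))$.

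For $n\geq1$, the divisor $T_p\,x(g_n)$ is the sum of $x(g_{n-1})$ and the $p$ conjugates of $x(g_{n+1})$ over $H_n$. Hence $\Tr_{H_{n+1}/H_n}y_{n+1}=a_py_n-y_{n-1}$; cf.\ \cite[\S2]{BD96}. It follows that the regularised points
$$z_n:=\alpha^{-n}(y_n-\alpha^{-1}y_{n-1})\in E(H_n)\otimes\ZZ_p\,,\qquad n\geq1\,,$$
are compatible under the trace maps. By Lemma~\ref{lemma_norms}, $z_n$ belongs to $M_n\otimes\ZZ_p$.

\begin{defn}
The \emph{$\Lambda$-adic height} of Heegner points is the element
$$\sH:=\Big(\sum_{\sigma\in G_n}\langle\sigma z_n,z_n\rangle_n\,\sigma^{-1}\Big)_{n\geq1}\in\varprojlim_n\QQ_p[G_n]\,.$$
For a prime $\ell\mid N^-$ with $p\mid c_\ell$, we define the \emph{theta element}
$$\theta_\ell:=\Big(\sum_{\tau\in G_n}\overline\kappa_\ell(\tau z_n)\,\tau^{-1}\Big)_{n\geq1}\in\FF_p[[G]]\,.$$
Both sequences are compatible under the projection maps, by \eqref{eq_projection} and the trace relations among the $z_n$.
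\end{defn}

\subsubsection{}
For a character $\chi$ of conductor $p^n$ with $n\geq 1$, we put $y_\chi=\sum_{\sigma\in G_n}\chi(\sigma)^{-1}\sigma y_n\in E(\chi)$. The point $y_{n-1}$ has trivial $\chi$- and $\chi^{-1}$-components. The $G_n$-invariance of the height therefore gives
\begin{equation}\label{eq_interpolation}
\chi(\sH)=\alpha^{-2n}\,|G_n|^{-1}\,\langle y_\chi,y_{\chi^{-1}}\rangle_n\,.
\end{equation}

\subsection{Ranks and $p$-adic $L$-functions}
The next two results are used only in \S\ref{subsec_proof}. The first is an extension of Kolyvagin's theorem. It applies because $E$ has a prime of multiplicative reduction, and hence no complex multiplication.

\begin{theorem}[Nekov\'a\v r {\cite[Theorem 3.2]{Nek07}}]\label{thm_nekovar}
If $y_\chi\neq0$, then $E(\chi)$ is one-dimensional.
\end{theorem}

When $p$ splits in $K$, we let $L_p(E_{/K},\chi,s)$ denote the restriction of the $p$-adic $L$-function of \cite[Theorem A]{Dis17} to the cyclotomic line through $\chi$, where $\chi$ corresponds to $s=1$. It vanishes at $s=1$, since the root number is $-1$ by \Heeg.

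\begin{theorem}[Disegni {\cite[Theorem B and Remark 1.3.2]{Dis17}}]\label{thm_disegni}
Suppose that $p$ splits in $K$ and that $\chi$ has conductor $p^n$ with $n\geq1$. If $\langle y_\chi,y_{\chi^{-1}}\rangle_n\neq0$, then $L_p'(E_{/K},\chi,1)\neq0$.
\end{theorem}

Indeed, the formula in loc.\ cit.\ expresses this height as a multiple of the derivative. The character $\chi$ is not exceptional in the sense of op.\ cit., being ramified at both primes above $p$. Moreover, $\varphi$ is $a_{r_0}-r_0-1$ times the parametrisation defined there by $\pi$ and the Hodge class.

\section{Theta elements modulo $p$}

In this section we fix a prime $\ell\mid N^-$ such that $p\mid c_\ell$, and such that $G_{\QQ_\ell}$ does not act on $E[p]$ by scalars. We shall prove that every branch of $\theta_\ell$ is non-zero.

\subsection{Specialisation of Heegner points at $\ell$}
Let $B'$ be the definite quaternion algebra of discriminant $N^-/\ell$. We use the theorem of \v Cerednik and Drinfeld in the following form.

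\begin{theorem}\label{thm_CD}
There exist an embedding $K\hookrightarrow B'$, an Eichler order $R'\subset B'$ of level $N^+$ containing $\cO_K$, an identification $\widehat B^{(\ell)}=\widehat B'^{(\ell)}$ respecting the orders and the embeddings of $K$, and a semistable model of $X$ over $\ZZ_\ell$ with the following properties. Put $\cX=B'^\times\backslash\widehat B'^\times/\widehat R'^\times$.
\begin{itemize}
\item[a)] The components of the geometric special fibre are rational, and they are indexed by $\cX\times\{0,1\}$. The thickness of each node divides $12$.
\item[b)] The involution $w_\ell$ exchanges $\cX\times\{0\}$ and $\cX\times\{1\}$, and Frobenius acts on the dual graph as $w_\ell$ does.
\item[c)] For $g\in\widehat B^{(\ell)\times}$, the point $x(g)\in X(K_\ell)$ specialises to a smooth point on the component $([g],0)$.
\end{itemize}
\end{theorem}

For (a) and (b), see \cite[Chapter III]{BC91} and \cite{Kur79,JL85}. The thickness of a node is the order of the unit group, modulo $\pm1$, of an order in $B'$. For (c), see \cite[\S5]{BD98} and \cite[\S3]{CV05}. It reflects the fact that the uniformisation is $\widehat B^{(\ell)\times}$-equivariant, and carries the points $x(g)$ to images of a fixed point of $K^\times$ on Drinfeld's half-plane. Since $\ell$ is inert, this fixed point lies over a vertex of the tree.

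\begin{proposition}\label{prop_F}
There is a non-zero function $F_\ell\colon\cX\to\FF_p$ such that $T_{r_0}F_\ell=a_{r_0}F_\ell$ and
\begin{equation}\label{eq_F}
\overline\kappa_\ell\big(\sigma_a\,\varphi(x(g))\big)=F_\ell(ag)\qquad\text{for all }a\in\widehat K^\times,\ g\in B_p^\times\,.
\end{equation}
\end{proposition}

\begin{proof}
We base change the model in Theorem~\ref{thm_CD} to the ring of integers of $\QQ_\ell^{\rm ur}$, and pass to its minimal resolution. A node of thickness $m$ is replaced by a chain of $m-1$ rational curves, and the special fibre remains reduced. The morphism $\varphi$ extends to a map from the smooth locus to the N\'eron model of $E$. There is therefore an $\FF_p$-valued function $f$ on the set of components such that
$$f(C)=\overline\kappa_\ell(\varphi(x))\qquad\text{whenever $x\in X(\QQ_\ell^{\rm ur})$ specialises to $C$}.$$
By Hensel's lemma, such a point $x$ exists for every $C$.

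We put $F_\ell(b)=f(b,0)$ for $b\in\cX$. By Theorem~\ref{thm_CD}(c), we have $F_\ell(g)=\overline\kappa_\ell(\varphi(x(g)))$ for all $g\in\widehat B^{(\ell)\times}$. This gives \eqref{eq_F}, since $K_\ell^\times=\QQ_\ell^\times\cO_{K,\ell}^\times$, so that neither side depends on the component of $a$ at $\ell$. By weak approximation, every class in $\cX$ is represented by an element of $\widehat B^{(\ell)\times}$. The identity $\varphi(T_{r_0}x)=a_{r_0}\varphi(x)$ thus yields $T_{r_0}F_\ell=a_{r_0}F_\ell$.

It remains to prove that $F_\ell\neq0$. Let $\Phi_J$ be the geometric component group of $J$ at $\ell$, and let $\beta\colon\Phi_J\to\FF_p$ be the map induced by $\overline\kappa_\ell\circ\pi$. By Raynaud's theorem \cite[\S9.6]{BLR90}, $\Phi_J$ is the group of degree zero formal sums of components, modulo the image of the intersection matrix. Since $\varphi(x)-\varphi(x')=(a_{r_0}-r_0-1)\,\pi(x-x')$, we have
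\begin{equation}\label{eq_beta}
f(C)-f(C')=(a_{r_0}-r_0-1)\,\beta(C-C')\,.
\end{equation}

Suppose that $F_\ell=0$. As $\varphi\circ w_\ell=\pm\varphi$, the function $f$ vanishes on all of $\cX\times\{0,1\}$. Let $C_1,\dots,C_{m-1}$ be an exceptional chain joining the original components $C_0$ and $C_m$. The relations $C_{i-1}-2C_i+C_{i+1}=0$ in $\Phi_J$, together with \eqref{eq_beta}, show that the values $f(C_i)$ form an arithmetic progression. Its two ends vanish and $p\nmid m$, so all of its terms vanish. Thus $f=0$, and $\beta=0$ by our choice of $r_0$.

The Jacobian $J$ has purely toric reduction at $\ell$. We write $J^{\rm an}=\mathbb T/L$, where $\mathbb T$ is an unramified torus and $L$ is the first homology group of the dual graph. The map $\pi$ lifts to a character $\omega$ of $\mathbb T$ over $\QQ_\ell^{\rm ur}$. The group $\Phi_J$ is a quotient of $\Hom(X^*(\mathbb T),\ZZ)$, and $\beta$ is evaluation at $\omega$, reduced modulo $p$. Hence $\omega\in pX^*(\mathbb T)$, and $\pi$ kills $\mathbb T[p]$. By \eqref{eq_surjective}, $E[p]$ is then a quotient of $J[p]/\mathbb T[p]\simeq L/pL$. By Theorem~\ref{thm_CD}(b), $G_{\QQ_\ell}$ acts on $L$ through $\{1,w_\ell\}$. Since $\pi\circ w_\ell=\pm\pi$, it acts on $E[p]$ by scalars, contrary to our assumption on $\ell$.
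\end{proof}

\subsection{Ihara's lemma}
Let us say that a function $F\colon B'^\times\backslash\widehat B'^\times\to\FF$ is \emph{admissible} if it is non-zero, is right invariant under $\widehat R''^\times$ for an Eichler order $R''\subset R'$ that is maximal at $r_0$, and satisfies $T_{r_0}F=a_{r_0}F$. An admissible function is never constant, because $a_{r_0}\not\equiv r_0+1\pmod p$. The function $F_\ell$ is admissible by Proposition~\ref{prop_F}.

\begin{lemma}\label{lemma_ihara}
Let $F$ be admissible for the order $R''$, and let $s\nmid Nr_0$ be a prime with $R''_s=R'_s$. Suppose that $h\in B_s'^\times$ moves the base vertex of the tree at $s$ to an adjacent vertex. Then, for every $c\in\FF$, the function $g\mapsto F(g)+cF(gh)$ is admissible for an order that agrees with $R''$ away from $s$.
\end{lemma}

\begin{proof}
We take the order whose component at $s$ is $R'_s\cap hR'_sh^{-1}$. Only the non-vanishing requires proof. If the function were zero, then $F$ would be right invariant under both $R_s'^\times$ and $hR_s'^\times h^{-1}$. These two groups generate a group containing $\SL_2(\QQ_s)$. The reduced norm maps $\widehat R''^\times$ onto $\widehat\ZZ^\times$, so strong approximation gives $\widehat B'^\times=B'^\times\,\SL_2(\QQ_s)\,\widehat R''^\times$. Hence $F$ would be constant, which it is not.
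\end{proof}

\subsection{Non-vanishing of theta elements}
We need the following consequence of Ratner's theorem.

\begin{theorem}[Cornut--Vatsal]\label{thm_CV}
Let $R''\subset B'$ be an Eichler order. Let $b_1,\dots,b_m\in\widehat K^\times$ be id\`eles such that $b_{i,p}/b_{j,p}\notin K^\times\QQ_p^\times$ whenever $i\neq j$. Then the map
$$\widehat K^\times\longrightarrow\big(B'^\times\backslash\widehat B'^\times/\widehat R''^\times\big)^m\,,\qquad a\longmapsto(b_1ag_n,\dots,b_mag_n)$$
is surjective for all sufficiently large $n$.
\end{theorem}

This is \cite[Corollary 2.10]{CV05}, applied to the definite algebra $B'$. The condition on the $b_i$ says that they are distinct modulo the $p$-rational elements of op.\ cit. The $g_n$ of \S\ref{subsubsec_tree} define pairwise distinct CM points in a single $p$-isogeny class. The only constraint on the image in loc.\ cit.\ comes from the set $\QQ_{>0}^\times\backslash\widehat\QQ^\times/\mathrm{nrd}(\widehat R''^\times)$, which is a single point for an Eichler order.

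\begin{proposition}\label{prop_theta}
For every character $\psi$ of $\Delta$, the branch $\theta_{\ell,\psi}\in\FF[[\Gamma]]$ is non-zero.
\end{proposition}

\begin{proof}
We write $\psi$ also for its reduction $\Delta\to\FF^\times$. Suppose that $\theta_{\ell,\psi}=0$. Let $n$ be large enough that $\Gal(H_\infty/H_n)\subset\Gamma$. The coefficients of the image of $\theta_{\ell,\psi}$ in $\FF[G_n/\Delta]$ all vanish, which means that
$$\sum_{\delta\in\Delta}\psi(\delta)^{-1}\,\overline\kappa_\ell(\delta\sigma_az_n)=0\qquad\text{for all }a\in\widehat K^\times\,.$$
By \eqref{eq_F} and the definition of $z_n$, we have
$$\overline\kappa_\ell(\sigma_az_n)=\alpha^{-n}\big(F_\ell(ag_n)-\alpha^{-1}F_\ell(ag_n\eta)\big)\,.$$

Let $\sigma_{b_1},\dots,\sigma_{b_m}\in\Delta$ be representatives for $\Delta/\Delta_0$. By Lemma~\ref{lemma_tower}(ii), each element of $\Delta$ is uniquely of the form $\sigma_{b_i\varpi_d}$ with $d\mid D'$. The id\`eles $\varpi_d$ commute with $a$, $g_n$ and $\eta$. We conclude that
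\begin{equation}\label{eq_relation}
\sum_{i=1}^m\psi(\sigma_{b_i})^{-1}F^\natural(b_iag_n)=0\qquad\text{for all }a\in\widehat K^\times\,,
\end{equation}
where
$$F^\natural(g):=\sum_{d\mid D'}\psi(\sigma_{\varpi_d})^{-1}\big(F_\ell(g\varpi_d)-\alpha^{-1}F_\ell(g\varpi_d\eta)\big)\,.$$
The function $F^\natural$ does not depend on $n$. It is obtained from $F_\ell$ by applying the operation of Lemma~\ref{lemma_ihara} once at each $s\mid D'$, with $h=\varpi_s$, and once at $p$, with $h=\eta$. Here $\varpi_s$ moves the base vertex to an adjacent one, because it lies in $R'_s$ and its reduced norm has valuation $1$. Hence $F^\natural$ is admissible.

By the definition of $\Delta_0$, the id\`eles $b_i$ satisfy the hypothesis of Theorem~\ref{thm_CV}. For large $n$, the relation \eqref{eq_relation} therefore gives $\sum_i\psi(\sigma_{b_i})^{-1}F^\natural(x_i)=0$ for \emph{arbitrary} $x_1,\dots,x_m\in\widehat B'^\times$. On varying $x_1$ alone, we find that $F^\natural$ is constant. This contradicts its admissibility.
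\end{proof}

\section{\texorpdfstring{The $\Lambda$-adic height}{The Lambda-adic height}}

\subsection{The congruence}
Let us put $t=\max_{\ell\mid N^-}t_\ell$, and let $S$ be the set of primes $\ell\mid N^-$ with $t_\ell=t$. For $\ell\in S$, we let $u_\ell\in\FF_p^\times$ be the reduction of the $p$-adic unit $2p^t\log_p(\ell)/c_\ell$. If $t\geq 0$, then $p\mid c_\ell$ for every $\ell\in S$, so that $\theta_\ell$ is defined.

\begin{theorem}\label{thm_congruence}
Suppose that $t\geq0$. Then $p^t\sH\in\ZZ_p[[G]]$, and
$$p^t\sH\equiv\sum_{\ell\in S}u_\ell\,\theta_\ell\,\theta_\ell^\iota\pmod p\,.$$
\end{theorem}

\begin{proof}
The point $z_n$ and its conjugates lie in $M_n\otimes\ZZ_p$. We apply Proposition~\ref{prop_polar} to $(\sigma z_n,z_n)$ and multiply by $p^t$. The error term then lies in $p^{t+1}\ZZ_p\subset p\ZZ_p$. The coefficient $2p^t\log_p(\ell)/c_\ell$ has valuation $t-t_\ell$, which is positive unless $\ell\in S$. Hence $p^t\langle\sigma z_n,z_n\rangle_n$ belongs to $\ZZ_p$, and
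$$p^t\langle\sigma z_n,z_n\rangle_n\equiv\sum_{\ell\in S}u_\ell\sum_{\tau\in G_n}\overline\kappa_\ell(\tau\sigma z_n)\,\overline\kappa_\ell(\tau z_n)\pmod p\,.$$
The inner sum is the coefficient of $\sigma^{-1}$ in the image of $\theta_\ell\theta_\ell^\iota$ in $\FF_p[G_n]$.
\end{proof}

\begin{corollary}\label{cor_mu}
Suppose that \Tam\ holds, and let $\psi$ be any character of $\Delta$. Then $\sH_\psi\neq0$, and its Iwasawa invariants are
$$\mu=-t_{\ell_0}\,,\qquad\lambda_\psi=\ord_{T=0}\theta_{\ell_0,\psi}+\ord_{T=0}\theta_{\ell_0,\psi^{-1}}\,.$$
If $\nu$ is a character of $\Gamma$ of sufficiently large order $p^k$, and $\chi=\psi\nu$ has conductor $p^n$, then
$$\ord_p\frac{\langle y_\chi,y_{\chi^{-1}}\rangle_n}{[H_n:K]}=-t_{\ell_0}+\frac{\lambda_\psi}{(p-1)p^{k-1}}\,.$$
\end{corollary}

\begin{proof}
Under \Tam\ we have $t=t_{\ell_0}\geq0$ and $S=\{\ell_0\}$. By Theorem~\ref{thm_congruence}, the image of $p^t\sH_\psi$ in $\FF[[\Gamma]]$ equals
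$$u_{\ell_0}\,\theta_{\ell_0,\psi}\,(\theta_{\ell_0,\psi^{-1}})^\iota\,.$$
Both theta elements are non-zero by Proposition~\ref{prop_theta}, and $\FF[[\Gamma]]$ is a domain. This proves the first assertion. The second follows from \eqref{eq_weierstrass} and \eqref{eq_interpolation}.
\end{proof}

For the trivial character $\psi$, the element $\sH_\psi$ is the value of the $\Lambda$-adic height pairing along the anticyclotomic $\ZZ_p$-extension on the Heegner class. The $\Lambda$-adic regulator is the image of this pairing (cf.\ the introduction of \cite{How05}), so it is non-zero.

\subsection{Proof of Theorem~\ref{thm_main}}\label{subsec_proof}
The group $\Delta$ has finitely many characters. By Corollary~\ref{cor_mu}, we therefore have $\langle y_\chi,y_{\chi^{-1}}\rangle_n\neq0$ for all but finitely many $\chi$. For such $\chi$, the points $y_\chi$ and $y_{\chi^{-1}}$ are non-zero, and they span $E(\chi)$ and $E(\chi^{-1})$ by Theorem~\ref{thm_nekovar}. This proves (i), and (iii) follows from Theorem~\ref{thm_disegni}.

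After tensoring with $\overline\QQ_p$, the kernel in (ii) becomes the direct sum of the spaces $E(\chi)$, where $\chi$ runs through the $(p-1)p^{n-1}$ characters of $\Gal(K_n/K)$ of order $p^n$. The height pairing over $K_n$ is a non-zero multiple of the restriction of $\langle\,,\,\rangle_m$, for any $m$ with $K_n\subset H_m$. Under it, $E(\chi)$ is orthogonal to $E(\chi')$ unless $\chi'=\chi^{-1}$. Hence (ii) follows from (i). \qed

\begin{remark}\label{rem_tie}
Suppose that $t\geq0$, that $S=\{\ell_1,\ell_2\}$ consists of two primes satisfying the condition in (\textbf{Tam2}), and that $-u_{\ell_1}u_{\ell_2}$ is not a square in $\FF_p$. Then Theorem~\ref{thm_main} still holds for the characters of the anticyclotomic $\ZZ_p$-extension. Indeed, on the trivial branch, the lowest term of $\theta_{\ell_i}\theta_{\ell_i}^\iota$ is $(-1)^{\lambda_i}e_i^2T^{2\lambda_i}$ for some $\lambda_i\geq0$ and $e_i\in\FF_p^\times$. The two lowest terms in Theorem~\ref{thm_congruence} cannot cancel, because $u_{\ell_1}e_1^2+u_{\ell_2}e_2^2\neq0$. For a general set $S$, we do not know how to exclude cancellation. \hfill$\triangle$
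\end{remark}

\subsection{Examples}\label{subsec_examples}

\subsubsection{}
Let $p=5$ and $K=\QQ(\sqrt{-11})$, and consider the semistable curve
$$E\colon y^2+xy=x^3-32\,,\qquad\Delta_E=-2^5\cdot23\cdot601\,.$$
We have $N^+=23$ and $N^-=2\cdot601$. Counting points gives $a_5=1$, so that $5$ is ordinary (and anomalous). It also gives $a_3=-2$. As $X^2+2X+3$ is irreducible modulo $5$, the hypothesis \Irr\ holds. Finally, $t_2=0$ and $t_{601}=-2$, and $2\not\equiv1\pmod5$, so that \Tam\ holds with $\ell_0=2$. Since $5$ splits in $K$, all three parts of Theorem~\ref{thm_main} apply.

\subsubsection{}
Let $p\geq5$ and $K$ be arbitrary. We choose a prime $\ell_0>3$ that is inert in $K$ and is a primitive root modulo $p^2$. These two conditions are independent unless $K\subset\QQ(\mu_p)$, in which case the second implies the first. We also choose a prime $r\nmid6pD\ell_0$ such that $-r$ is not a square modulo $p$. Consider the elliptic curves $E_{/\QQ}$ with the following properties:
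\begin{itemize}
\item $E$ has good reduction at the primes dividing $6pDr$, it is ordinary at $p$, and $a_r=0$;
\item $E$ has reduction of type $\mathrm I_p$ at $\ell_0$, and $\Delta_E/\ell_0^p$ is square-free;
\item $\varepsilon_K(|\Delta_E|)=1$, where $\varepsilon_K$ is the quadratic character attached to $K$.
\end{itemize}
The condition at $r$ implies \Irr. We have $N=|\Delta_E|/\ell_0^{p-1}$, so $\varepsilon_K(N)=1$ and \Heeg\ holds. Moreover, $t_{\ell_0}=0$ and $t_\ell<0$ for the other primes $\ell\mid N^-$. As $\ell_0\not\equiv1\pmod p$, the hypothesis \Tam\ holds as well.

Since $\varepsilon_K(-1)=-1$, the third property can be ensured by fixing the class of $\Delta_E$ modulo $D$ and then choosing its sign. Our set therefore contains a large family of elliptic curves in the sense of Bhargava and Shankar. By \cite[\S3]{BS15}, such a family has positive density when elliptic curves are ordered by height.

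\end{document}
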